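\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bA}{{\mathbf A}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bd}{{\mathbf d}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\sH}{{\mathsf H}}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\bra}{\langle}
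\newcommand{\ket}{\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Unipotent orbits over function fields]
{Unipotent orbits over function fields: Manin's conjecture and equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over a global function field, containing a dense orbit
of a split unipotent group with split stabilizer. We prove Manin's conjecture for $X$, with
Peyre's constant and with equidistribution. In fact we find the asymptotic number of rational
points of each large multidegree. The group may be noncommutative and acts on one side only.
There are no conditions on the characteristic, on the size of the constant field or on the
singularities of the boundary. The proof rests on a description of the automorphic characters
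of unipotent groups by Brauer classes on Weil restrictions along the Frobenius morphism.
\end{abstract}

\maketitle

\section*{Introduction}
Let $C$ be a smooth projective geometrically connected curve of genus $g_C$ over a finite field
$\bF_q$ of characteristic $p$. Let $F$ be its function field and $\bA$ the ring of adeles.
Fix a split unipotent $F$-group $G$ and a split subgroup $H\ne G$. Here split means
a successive extension of copies of $\bG_a$; over a perfect field every smooth connected
unipotent group is split.

Consider a smooth projective $G$-variety $X$ over $F$ with a dense open orbit $Y=G/H$.
For $H=1$ these are the one-sided equivariant compactifications of $G$. The class also contains
flag varieties of split groups, smooth Schubert varieties and Bott--Samelson resolutions, and it is closed under
blowing up smooth invariant subvarieties. The irreducible components $D_1,\dots,D_r$ of
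$X\setminus Y$ form a basis of $\Pic X$, and $-K_X=\sum\ka_\al D_\al$ with $\ka_\al\ge 1$.
Logarithmic heights attached to the $D_\al$ give a multidegree $h:Y(\bA)\to\bZ^r$, and
they define Peyre's Tamagawa measure $\tau$ on $X(\bA)$. For a compact open subset
$\Om\subset X(\bA)$ put
\[
N(\Om,\bd)=\#\{y\in Y(F)\cap\Om:\ h(y)=\bd\}.
\]
We write $\bd\to\infty$ if $\min_\al d_\al\to\infty$. Let $\bF_{q^{e_\al}}$ be the algebraic closure
of $\bF_q$ in the function field of $D_\al$. The main result of the paper is the following.

\begin{thm}\label{th1}
As $\bd\to\infty$, one has
\[
N(\Om,\bd)=\bigl(c(\Om,\bd)+o(1)\bigr)\,q^{\ka\cdot\bd},
\]
where $c(\Om,\bd)$ depends only on the residues of the $d_\al$ modulo $e_\al$ and has mean value
$(\log q)^r\tau(\Om)$. In particular, if all $D_\al$ are geometrically irreducible, then
$q^{-\ka\cdot\bd}N(\Om,\bd)$ tends to $(\log q)^r\tau(\Om)$.
\end{thm}

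This is the ``all the heights'' form (see \cite{P2}, \cite{LT}) of the conjecture of Manin and
Peyre (see \cite{FMT}, \cite{BM} and, for function fields, \cite{P1}). It implies the usual form.
Let $\sH$ be an anticanonical height with values in $q^{\bZ}$ and let $\tau_\sH$ be its Tamagawa
measure. Put $e=\gcd_\al(\ka_\al e_\al)$ and $\al^*(X)=\prod\ka_\al^{-1}$.

\begin{thm}\label{th2}
Let $\Om\subset X(\bA)$ be a nonempty compact open subset and let $N_m$ be the number of
$y\in Y(F)\cap\Om$ with $\sH(y)=q^m$. Then, as $m\to\infty$,
\[
\frac1e\sum_{j=m}^{m+e-1}\frac{N_j}{q^j}\sim
\al^*(X)\tau_\sH(\Om)\frac{(\log q)^r}{(r-1)!}\,m^{r-1}.
\]
Moreover, $(s-1)^r\sum_{y\in Y(F)\cap\Om}\sH(y)^{-s}$ tends to $\al^*(X)\tau_\sH(\Om)$ as $s\to1^+$.
For $\Om=X(\bA)$ this is Peyre's constant.
\end{thm}

Over number fields the conjecture was proved for compactifications of vector groups in \cite{CT}
and for two-sided compactifications of unipotent groups in \cite{ST}. The recent preprint \cite{M},
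also over number fields, deals with compactifications of more general groups and homogeneous
spaces, unipotent groups among them. Over function fields the conjecture is known for flag
varieties \cite{P1} and toric varieties \cite{Bo}. The closest result is due to Alfaraj \cite{A}.
He treats compactifications of $\bG_a^n$ with strict normal crossings boundary and, under further
conditions, of its forms. (For a motivic version in characteristic zero see \cite{Fa}.)
We know of no earlier general result for noncommutative $G$ in characteristic $p$, even in the two-sided case.
For $G=\bG_a^n$, Theorem \ref{th2} removes the normal crossings hypothesis, which one cannot
arrange in the absence of resolution of singularities.

The orbit method used in \cite{ST} is not available in characteristic $p$. Even a character of
$G(\bA)$ trivial on $G(F)$ need not come from a homomorphism $G\to\bG_a$, and it may be nontrivial on the
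derived group (Example \ref{wild}). The key step is to show that all these characters are
nevertheless detected by the boundary divisors of $X$. Let $\tau_v$ be the local factors of $\tau$.

\begin{thm}\label{th3}
Let $\eta\ne1$ be a continuous character of $G(\bA)$, trivial on $G(F)$ and on $H(\bA)$. Then
$\sum_v\tau_v\{y\in Y(F_v):\ \eta(y)\ne1\}=\infty$.
\end{thm}

For the proof we replace $X$ by its Weil restriction along a power of the Frobenius morphism.
This variety is smooth and has the same local points as $X$. A power of $\eta$ becomes
a cyclic Brauer class on its open part, and the purity theorem \cite{Ce} applies.
Theorem \ref{th1} then follows by induction along a central series of $G$.

Our method gives no explicit error term. It also does not cover heights which are not proportional to the
anticanonical one, or nonsplit groups. These are treated in \cite{A} in the setting of that paper,
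and it would be interesting to handle them in general.

The plan of the paper is the following.\\
Section $1$ contains the notation for groups, heights and measures.\\
Section $2$ computes the adelic volumes.\\
Section $3$ describes the automorphic characters of order $p$.\\
Section $4$ studies their ramification and proves Theorem \ref{th3}.\\
Section $5$ proves Theorems \ref{th1} and \ref{th2} and gives examples.

\section{Definitions and notations}
For a place $v$ of $F$ let $F_v$, $\cO_v$, $k_v$ be the completion, its ring of integers and the
residue field, and let $q_v=q^{\deg v}=\#k_v$. Let $F^s$ be a separable closure of $F$.
Put $n=\dim Y$ and let $y_0\in Y(F)$ be the base point.
We use the following standard properties of split unipotent groups
(see \cite{Br}, \cite{Co}, \cite{O}).
\begin{itemize}
\item The varieties $G$ and $Y$ are affine spaces over $F$, and $G\to Y$ has a section
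$\sigma$ with $\sigma(y_0)=1$. Thus $Y(R)=G(R)/H(R)$ for each $F$-algebra $R$.
\item There are split normal subgroups $G=G_0\supset\dots\supset G_N=1$ with
$[G,G_j]\subset G_{j+1}$ and $G_j/G_{j+1}\simeq\bG_a$. In particular, $G$ is killed by $p^N$.
\item The quotient $[G]=G(\bA)/G(F)$ is compact of Tamagawa volume $1$. For each $v$ the set
$G(F_v)G(F)$ is dense in $G(\bA)$ (strong approximation), and $G(F)$ is dense in $G(F_v)$.
\end{itemize}
An \emph{automorphic character} is a continuous character of $G(\bA)$ trivial on $G(F)$.
Its order divides $p^N$. If it is trivial on one $G(F_v)$, then it is trivial.

Since $Y$ is an affine space, the $D_\al$ are divisors and form a basis of $\Pic X$.
Let $F_\al$ be the separable closure of $F$ in $F(D_\al)$; its constant field is $\bF_{q^{e_\al}}$.
Then $\Pic X_{F^s}$ is a permutation Galois module with $L$-function
$L(s)=\prod_\al\zeta_{F_\al}(s)$. Let $\om$ be a nowhere vanishing $n$-form on $Y$.
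It is $G$-invariant, and we write $\mathrm{div}\,\om=-\sum\ka_\al D_\al$.
The next lemma is proved as for vector groups (see \cite{CT}).

\begin{lem}\label{kappa}
The divisors $D_\al$ generate the effective cone, and $\ka_\al\ge1$.
\end{lem}
\begin{proof}
Each line bundle on $X$ comes from a boundary divisor, so it is $G$-linearized. A nonzero space of
sections contains a nonzero $G$-fixed vector, whose divisor lies in the boundary. This proves the first claim.
For the second we work over $\overline F$. The vector fields from $\mathrm{Lie}\,G$ generate $T_Y$,
because $H$ is smooth, and they are tangent to the reduced boundary. Their $n$-fold wedge products
therefore span a nonzero $G$-submodule of $H^0(X,-K_X)$ consisting of sections vanishing on the boundary.
A fixed vector in it is a multiple of $\om^{-1}$.
\end{proof}

It follows that Peyre's cone constant is $\al^*(X)=\prod\ka_\al^{-1}$. Since
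$H^1(F,\Pic X_{F^s})=0$ and $X(F)$ is dense in $X(\bA)$, the constant predicted in \cite{P1} is
$\al^*(X)\tau_\sH(X(\bA))$.

Fix a sufficiently large finite set of places $S_0$ and a smooth projective model $\cX$ of $X$ over
$C\setminus S_0$. Let $\cD_\al$ be the closure of $D_\al$. We assume that a model of $G$ acts on
$\cX$ preserving the $\cD_\al$, that $\cY=\cX\setminus\bigcup\cD_\al$ is a relative affine space,
and that the divisor of $\om$ on $\cX$ is $-\sum\ka_\al\cD_\al$.
Choose functions $h_{\al,v}:Y(F_v)\to\bZ$ with two properties:
\begin{itemize}
\item if $\rho$ is an equation of $D_\al$ on an open set $U\subset X$, then
$h_{\al,v}-\deg v\cdot\ord_v\rho$ extends to a locally constant function on $U(F_v)$;
\item for $v\notin S_0$, the value $h_{\al,v}(y)$ is $\deg v$ times the intersection multiplicity of
$y\in\cX(\cO_v)$ with $\cD_\al$.
\end{itemize}
Put $h_v=(h_{\al,v})_\al$ and $h=\sum_vh_v$. The coordinates of $h$ are bounded below on $Y(\bA)$,
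and the fibers of $h$ are compact.

The Tamagawa measure on $Y(\bA)$ is $dy=q^{n(1-g_C)}\prod_v|\om|_v$. We regard
$\tau_v=q^{-\ka\cdot h_v}|\om|_v$ as a finite measure on $X(F_v)$. For $v\notin S_0$ it gives mass
$q_v^{-nj}$ to each fiber of $\cX(\cO_v)\to\cX(\cO_v/\mathfrak m_v^j)$, $j\ge1$. Peyre's measure is
\[
\tau=\lim_{s\to1}(s-1)^rL(s)\cdot q^{n(1-g_C)}\prod_vL_v(1)^{-1}\tau_v.
\]
The anticanonical heights of Theorem \ref{th2} are the functions $\sH=q^{\ka\cdot h+\phi}$ with
$\phi:X(\bA)\to\bZ$ locally constant. For such a height, $\tau_\sH=q^{-\phi}\tau$.

A \emph{box} is a set $\Om=\prod_v\Om_v$, where $\Om_v\subset X(F_v)$ is compact open and equals
$X(F_v)$ for almost all $v$. Each compact open subset of $X(\bA)$ is a finite disjoint union of
boxes. So it suffices to prove Theorems \ref{th1} and \ref{th2} for boxes.

\section{Volumes}
Let $V(\Om,\bd)$ be the $dy$-volume of $\{y\in Y(\bA)\cap\Om:\ h(y)=\bd\}$. Denote by $\cA$ the
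algebra of Laurent series in $T_1,\dots,T_r$ with exponents bounded below and with absolutely
summable coefficients. We equip it with the $\ell^1$-norm. Put $c_0=(\log q)^r\prod e_\al$.

\begin{prop}\label{vol}
For each box $\Om$ there exists $U_\Om\in\cA$ such that
\[
\sum_\bd q^{-\ka\cdot\bd}V(\Om,\bd)T^\bd=\frac{U_\Om(T)}{\prod_\al(1-T_\al^{e_\al})},
\qquad U_\Om(1,\dots,1)=c_0\tau(\Om).
\]
\end{prop}
\begin{proof}
The left hand side equals $q^{n(1-g_C)}\prod_vZ_v$, where $Z_v=\int_{\Om_v}T^{h_v}d\tau_v\in\cA$.
We compute $Z_v$ for almost all $v$. The set $\cY(\cO_v)$ contributes $1$.
The nonregular locus of $\bigcup\cD_\al$ has codimension at least two in $\cX$, so the points
reducing to it have measure $O(q_v^{-2})$. Let $x\in\cD_\al(k_v)$ be outside this locus. An equation of
$\cD_\al$ at $x$ has a nonzero linear part in a uniformizer of $\cO_v$ and $n$ relative coordinates.
Hence among the points of $\cX(\cO_v)$ reducing to $x$, a proportion at most $q_v^{-1}$
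meets $\cD_\al$ with multiplicity greater than one. By the Lang--Weil estimate,
$\#\cD_\al(k_v)=n_{\al,v}q_v^{n-1}+O(q_v^{n-3/2})$, where $n_{\al,v}$ is the number of places of
$F_\al$ of degree one over $v$. Therefore
\[
Z_v=1+\sum_\al n_{\al,v}q_v^{-1}T_\al^{\deg v}+O(q_v^{-3/2})
\]
in the norm of $\cA$.

Let $\zeta_\al(T_\al)$ be the function $\zeta_{F_\al}(s)$ written in the variable $T_\al=q^{1-s}$.
The Euler factor of $\prod_\al\zeta_\al$ at $v$ has the same expansion as $Z_v$. So the product over
$v$ of the ratios converges in $\cA$, and its value at $(1,\dots,1)$ is $\prod_vL_v(1)^{-1}\tau_v(\Om_v)$.
Finally, $(1-T_\al^{e_\al})\zeta_\al$ is a polynomial divided by $1-(T_\al/q)^{e_\al}$. It belongs
to $\cA$, and its value at $1$ is $e_\al\log q\cdot\Res_{s=1}\zeta_{F_\al}(s)$.
\end{proof}

Let $c(\Om,\bd)$ be the sum of the coefficients of $U_\Om$ over all exponents $\bd'$ with
$d'_\al\equiv d_\al\pmod{e_\al}$ for all $\al$. Its mean value is $(\log q)^r\tau(\Om)$.

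\begin{cor}\label{volcor}
The numbers $q^{-\ka\cdot\bd}V(\Om,\bd)$ are bounded and equal $c(\Om,\bd)+o(1)$ as $\bd\to\infty$.
One has $0\le c(\Om,\bd)\le c_0\tau(\Om)$.
\end{cor}
\begin{proof}
These numbers are the partial sums, over $\bd'\le\bd$, of the series defining $c(\Om,\bd)$.
So $c(\Om,\bd)\ge0$, and the sum of $c(\Om,\bd)$ over all residues is $c_0\tau(\Om)$.
\end{proof}

\section{Automorphic characters}
\subsection{Algebraic functions}
Fix $t\in F\setminus F^p$ and write $x'=dx/dt$. For $x\in\bA$ put
\[
\bra x\ket_v=\Tr_{k_v/\bF_p}\Res_v(x_v\,dt),\qquad \bra x\ket=\sum_v\bra x\ket_v\in\bF_p.
\]
The continuous homomorphisms $\bA/F\to\bF_p$ are exactly the maps $x\mapsto\bra ax\ket$ with $a\in F$.
We have $\bra x'\ket=0$ and $\bra t^{p-1}x^p\ket=\bra x\ket$. For
$a=\sum_{i=0}^{p-1}t^ia_i^p\in F$ put $\mathrm C(a)=a_{p-1}$ (the Cartier operator). Then
\begin{equation}\label{cartier}
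\bra ax^p\ket=\bra \mathrm C(a)x\ket,
\end{equation}
and $\mathrm C(a)=0$ if and only if $a=\beta'$ for some $\beta\in F$.
Let $\psi$ be a nontrivial character of $\bF_p$.

\begin{example}\label{wild}
Consider the group of triples with the multiplication
\[
(x,y,z)(\tilde x,\tilde y,\tilde z)=(x+\tilde x,\ y+\tilde y,\ z+\tilde z+x^p\tilde y^p).
\]
By \eqref{cartier}, $\psi\bra z\ket$ is an automorphic character. It is nontrivial on the adelic points
of the derived group. Next, let $G$ be the group of Witt vectors $(x_0,x_1)$ of length two. Then
$\psi\bra t(x_1'+x_0^{p-1}x_0')\ket$ is an automorphic character of order $p$. It is nontrivial
on the subgroup $x_0=0$, which is killed by all homomorphisms $G\to\bG_a$.
\end{example}

Let $Q>1$ be a power of $q$. Each $x\in\bA$ has a unique expression
$x=\sum_{i=0}^{Q-1}t^ix_{(i)}^Q$ with $x_{(i)}\in\bA$. We call the $x_{(i)}$ the
\emph{$Q$-coordinates} of $x$. They are continuous and additive in $x$.

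\begin{dfn}
A function $\bA^m\to\bF_p$ is \emph{algebraic} if it has the form $\bra P\ket$, where $P$ is a
polynomial over $F$ in the $Q$-coordinates of the arguments, for some $Q$.
\end{dfn}

The $Q$-coordinates are polynomials in the $Q\tilde Q$-coordinates, and the
$\tilde Q$-coordinates of $x_{(i)}$ are among the $Q\tilde Q$-coordinates of $x$. Also $x$, $x'$
and the $Q$-coordinates of any polynomial in the arguments are polynomials in the $Q$-coordinates.
So the algebraic functions form a vector space, stable under polynomial substitutions over $F$ and
under the substitutions $x\mapsto x_{(i)}$. In particular, the notion makes sense on
$G(\bA)$ and $Y(\bA)$. Algebraic functions are continuous and vanish at rational points.

For a function $f$ on a group put $\delta f(x,y)=f(xy)-f(x)-f(y)$. The aim of this section is
the following theorem.

\begin{thm}\label{alg}
Let $f:G(\bA)\to\bF_p$ be continuous and vanish on $G(F)$. If $\delta f$ is algebraic, then $f$ is
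algebraic. In particular, each automorphic character of order $p$ equals $\psi\circ f$ with $f$ algebraic.
\end{thm}

We call a polynomial \emph{reduced} if none of its monomials has all exponents divisible by $p$.
In particular, a reduced polynomial has no constant term.

\begin{lem}\label{red}
For each $P\in F[x_1,\dots,x_m]$ there is a unique reduced polynomial $\tilde P$ with
$\bra P\ket=\bra\tilde P\ket$ on $\bA^m$.
\end{lem}
\begin{proof}
Existence follows from \eqref{cartier}. Let $P\ne0$ be reduced. We have to show that $\bra P\ket\ne0$.
Take a place $v$ of large degree, so that the nonzero coefficients of $P$ are units at $v$ and
$\pi=t-t(v)$ is a uniformizer. Let $x_j$ be the adele equal to $\lambda_j/\pi+\mu_j$ at $v$ and to
zero elsewhere, where $\lambda_j,\mu_j\in k_v$. Then $\bra P(x)\ket=\Tr R(\lambda,\mu)$ for a
polynomial $R$ over $k_v$. If $\lambda^a\mu^b$ occurs in $R$, then $x^{a+b}$ occurs in $P$.
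So $R$ is reduced and $\deg R\le\deg P$. The part of $R$ linear in $\lambda$ is the reduction of
$\sum_j\lambda_j(\pa P/\pa x_j)(\mu)$, so $R\ne0$.

Now $\Tr R=\sum_iR^{p^i}$, $0\le i<[k_v:\bF_p]$. Modulo the relations $u^{q_v}=u$ for the variables $u$,
taking $p$-th powers shifts the base $p$ digits of the exponents cyclically.
Each monomial of $R$ has a nonzero digit in the lowest position, and all its digits lie in a
bounded range. So for large $q_v$ the shifted monomials are pairwise distinct, and $\Tr R$ is a nonzero function.
\end{proof}

\subsection{The additive group}
Put $\Delta_xf(w)=f(w+x)-f(w)$. We say that $f$ has degree at most $\ell$ if all its $(\ell+1)$-fold
differences vanish. The proof of the next lemma follows the integration of symmetric multilinear
forms over $\bF_p$ in \cite{TZ}. The additional point is to keep the primitive algebraic.

\begin{lem}\label{Ga}
Theorem \ref{alg} holds for $G=\bG_a$.
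\end{lem}
\begin{proof}
Algebraic functions have finite degree, and
\begin{equation}\label{second}
\Delta_x\Delta_yf(w)=\delta f(w+x,y)-\delta f(w,y).
\end{equation}
So $f$ has finite degree $\ell$, and we argue by induction on $\ell$. If $\ell\le1$, then $f$ is additive,
hence $f(x)=\bra ax\ket$. Let $\ell\ge2$, and let $\delta f$ be given in $Q$-coordinates.
Put $f_i(x)=f(t^ix^Q)$. Then $f(x)-\sum_if_i(x_{(i)})$ is a sum of values of $\delta f$, and
it is algebraic. It suffices to treat each $f_i$. We may therefore assume that
$\delta f(x,y)=\bra c(x,y)\ket$ with $c\in F[x,y]$.

The function $B(x_1,\dots,x_\ell)=\Delta_{x_1}\cdots\Delta_{x_\ell}f$ is symmetric and additive in each
argument. By \eqref{second}, $B=\bra P\ket$ for a reduced polynomial $P$. The uniqueness in Lemma
\ref{red} shows that $P$ is symmetric and additive in each variable. Hence
\[
P=\sum_Ib_I\,x_1^{p^{i_1}}\cdots x_\ell^{p^{i_\ell}},\qquad I=(i_1,\dots,i_\ell),\quad \min I=0,
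\]
and $b_I$ depends only on the multiplicities $m_i$ with which the numbers $i$ occur in $I$.

Suppose that $\ell\ge p$. Since $\Delta_x^p=\Delta_{px}=0$, the function $B$ vanishes for
$x_1=\dots=x_p=x$. After this substitution the terms with $i_1,\dots,i_p$ not all equal cancel,
because the multinomial coefficients are divisible by $p$. What remains of $P$ is
\[
\sum_{i,J}b_{(i,\dots,i,J)}\,x^{p^{i+1}}\prod_{l>p}x_l^{p^{j_l}},\qquad J=(j_{p+1},\dots,j_\ell).
\]
The terms with $0\in J$ are reduced. If $0\notin J$, then $i=0$, and \eqref{cartier} turns the term into
$\mathrm C(b_{(0,\dots,0,J)})\,x\prod x_l^{p^{j_l-1}}$. All the resulting monomials are reduced and distinct.
By Lemma \ref{red} their coefficients vanish. So, for any $\ell$, each $I$ with $b_I\ne0$ is of one of two types:
\begin{itemize}
\item[(a)] $m_i<p$ for all $i$;
\item[(b)] $m_0=p$, $m_i<p$ for $i>0$, and $b_I=\beta_I'$ with $\beta_I\in F$.
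\end{itemize}
According to the type, put
\[
f_I(x)=\Bigl\langle b_I\prod_{i\ge0}\frac{x^{m_ip^i}}{m_i!}\Bigr\rangle
\qquad\text{or}\qquad
f_I(x)=\Bigl\langle \beta_I\,x^{p-1}x'\prod_{i\ge1}\frac{x^{m_ip^i}}{m_i!}\Bigr\rangle .
\]
These functions are algebraic, and in each bracket we have a product of $\ell$ additive functions of $x$.
The $\ell$-fold difference of such a product is its symmetrization. We claim that for $f_I$ we get the part of $B$
given by the rearrangements of $I$. This is clear in type (a). In type (b) a rearrangement contributes
$(p-1)!\,\bra\beta_Iu'w^p\ket$, where $u$ is the product of the $x_l$ with $i_l=0$ and $w^p$ is the product of the
remaining factors $x_l^{p^{i_l}}$. Since $\bra(\beta_Iuw^p)'\ket=0$, this equals $\bra b_Iuw^p\ket$, as claimed.

Subtracting from $f$ one function $f_I$ for each class of rearrangements, we obtain a function of degree
less than $\ell$ which satisfies the hypotheses. It is algebraic by induction.
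\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
We use induction on $\dim G$. Let $Z=G_{N-1}\simeq\bG_a$. By Lemma \ref{Ga} the restriction of $f$ to
$Z(\bA)$ is algebraic. Choose a section $\iota$ of the morphism $G\to G/Z$ and write
$\iota(x)\iota(y)=\iota(xy)c(x,y)$ with $c(x,y)\in Z$. Applying $f$ to this identity gives
\[
\delta(f\circ\iota)(x,y)=\delta f(\iota(x),\iota(y))-f(c(x,y))-\delta f(\iota(xy),c(x,y)).
\]
The right hand side is algebraic, so $f\circ\iota$ is algebraic by induction. It remains to note that
$f(\iota(x)z)=f(\iota(x))+f(z)+\delta f(\iota(x),z)$.
\end{proof}

\section{Ramification}
In this section we prove the following proposition.

\begin{prop}\label{ram}
Let $\eta$ be an automorphic character of order $p$, trivial on $H(\bA)$. There exist a set of places
$\Sigma$ and nonempty compact open subsets $W_v\subset Y(F_v)$, $v\in\Sigma$, such that
\begin{enumerate}
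\item $h_v$ is constant on $W_v$;
\item $\sum_{v\in\Sigma}\tau_v(W_v)=\infty$;
\item the $\tau_v$-proportion of $y\in W_v$ with $\eta(\sigma(y))=1$ tends to $1/p$ as $q_v\to\infty$.
\end{enumerate}
\end{prop}

Theorem \ref{th3} follows by applying the proposition to a power of order $p$ of the given character.
The statement is a wild and quantitative relative of Harari's theorem on ramified Brauer classes
\cite[Th\'eor\`eme 2.1.1]{H}. For forms of $\bG_a^n$ the relation between characters and Brauer classes
appears in \cite{A}. The reduction of pole orders below is modeled on Kato's Swan conductor \cite{K}.
For related results on the evaluation of wild classes see \cite{BN}, \cite{V}.

\subsection{Restriction along Frobenius}
By Theorem \ref{alg}, we have $\eta(\sigma(y))=\psi\bra P(y)\ket$ on $Y(\bA)$, where $P$ is a polynomial in the
$Q$-coordinates of $y$. Subtracting a constant, we may assume that $P(y_0)=0$. Then
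\begin{equation}\label{local}
\eta(\sigma(y))=\psi\bra P(y)\ket_v,\qquad y\in Y(F_v).
\end{equation}

Let $\varphi:C\to C$ be the $Q$-th power Frobenius morphism. It is finite and flat of degree $Q$.
Denote by $X^\flat$, $Y^\flat$, $\cX^\flat$, $\cY^\flat$ the Weil restrictions along $\varphi$.
The scheme $\cX^\flat$ is smooth over $C\setminus S_0$ of relative dimension $M=nQ$
(see \cite[7.6]{BLR}). The variety $X^\flat$ is geometrically connected (see \cite[A.5.9]{CGP}) and
contains $Y^\flat$ as an open subset. The isomorphism $F_v\otimes_{F,\varphi}F\to F_v$,
$x\otimes a\mapsto x^Qa$, and its integral version give
\begin{equation}\label{points}
\cX^\flat(\cO_v)=\cX(\cO_v)=X(F_v)=X^\flat(F_v),\qquad v\notin S_0 .
\end{equation}
We need three properties of this identification.

First, $Y^\flat$ is the affine space of $Q$-coordinates. So $P$ is a regular function on $Y^\flat$.

Second, $\cX^\flat(\cO_v/\mathfrak m_v^j)=\cX(\cO_v/\mathfrak m_v^{Qj})$. So $\tau_v$ gives mass $q_v^{-Mj}$ to
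each fiber of the reduction of $\cX^\flat(\cO_v)$ modulo $\mathfrak m_v^j$.

Third, pull $\cD_\al$ back under the tautological morphism $\cX^\flat\times_{C,\varphi}C\to\cX$ and take
the norm to $\cX^\flat$. We get an effective Cartier divisor $\cD_\al^\flat$ disjoint from $\cY^\flat$. The norm
along $\varphi$ preserves $\ord_v$. Hence $h_{\al,v}(y)$ is $\deg v$ times the intersection multiplicity
of $y\in\cX^\flat(\cO_v)$ with $\cD_\al^\flat$.

\subsection{A ramified divisor}
For a field $K$ of characteristic $p$ there is a homomorphism $\Om^1_{K/\bF_p}\to\Br K$
sending $a\,db/b$ to the cyclic algebra $[a,b)$. It kills the exact forms and the forms $(a^p-a)\,db/b$
(see \cite[9.2]{GS}). For $K\supset F$ and $R\in K$ let $\{R\}=[tR,t)$ be the class of $R\,dt$. If $R$ is a
regular function on an $F$-scheme, then $\{R\}$ is defined on that scheme. For $R\in F_v$ the local
invariant of $\{R\}$ is $\bra R\ket_v/p$ (see \cite[XIV, \S5]{Se}).

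From now on $K$ is the function field of $X^\flat_{F^s}$. The purity theorem \cite{Ce} says that the Brauer group
of a regular integral noetherian scheme is the intersection, inside the Brauer group of its function field, of
the Brauer groups of its local rings of dimension one.

\begin{lem}\label{div}
There is a prime divisor $\Gamma$ on $X^\flat_{F^s}$ such that $\{P\}\in\Br K$ does not come from the local
ring $\cO_\Gamma$.
\end{lem}
\begin{proof}
Otherwise $\{P\}$ extends to $X^\flat_{F^s}$ by purity. Then it extends to $\cX^\flat\times_CB$, where $B$ is
a dense open subset of the curve of some finite Galois extension of $F$. Take a place $v$ which splits completely
in this extension and lies under a point of $B$. Since $\Br\cO_v=0$, formulas \eqref{local} and \eqref{points} give
$\eta(\sigma(y))=1$ for all $y\in Y(F_v)$. So $\eta$ is trivial on $G(F_v)=\sigma(Y(F_v))H(F_v)$. Hence $\eta=1$,
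a contradiction.
\end{proof}

The divisor $\Gamma$ does not meet $Y^\flat$. Let $E$ be its function field. Among the functions $R\in K$ with
$\{R\}=\{P\}$ choose one with the smallest order of pole $m$ along $\Gamma$. By Lemma \ref{div}, $m\ge1$.
We now choose a uniformizer $\rho$ of $\cO_\Gamma$, \'etale coordinates $u_1,\dots,u_M$ over $F^s$ at the generic
point of $\Gamma$, and derivations $\xi_1,\dots,\xi_M$. Write $\pa_i=\pa/\pa u_i$. There are two cases.

\emph{Separable case:} $t\notin E^p$. Since $t$ is a $p$-basis of $F^s$, the extension $E/F^s$ is separable. So we can take
$u_1=\rho$. Put $\xi_1=\rho\pa_1$ and $\xi_i=\pa_i$ for $i\ge2$. The common kernel of $\pa_2,\dots,\pa_M$ on $E$ is
$F^sE^p=\sum_{i<p}t^iE^p$.

\emph{Inseparable case:} $t\in E^p$. Choose $w\in\cO_\Gamma$ such that $\rho=t-w^p$ vanishes on $\Gamma$. Take any \'etale
coordinates and put $\xi_i=\pa_i$; note that $\pa_i\rho=0$. The space $\Om^1_{\cO_\Gamma/\bF_p}\otimes E$ has the basis
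$d\rho=dt,du_1,\dots,du_M$. Hence $\rho$ is a uniformizer and the $du_i$ form a basis of $\Om^1_{E/\bF_p}$. So the
common kernel of $\pa_1,\dots,\pa_M$ on $E$ is $E^p$.

In both cases write $R=a\rho^{-m}$, and let $\bar a\in E^*$ be the residue of $a$.

\begin{lem}\label{normal}
In the inseparable case with $m=1$, the polynomial $x^p-x-\bar a$ is irreducible over $E$. In all other cases there is
an index $i$ such that $\xi_iR$ has a pole of order exactly $m$ along $\Gamma$.
\end{lem}
\begin{proof}
Assuming the contrary, we lower $m$. In the separable case, $\xi_1$ gives $p\mid m$, and the other $\xi_i$ give
$\bar a=\sum_{i<p}t^i\bar b_i^p$ with $b_i\in\cO_\Gamma$. Thus $R$ differs from $\sum_it^i(b_i\rho^{-m/p})^p$ by a function
with a smaller pole. The class of this sum is $\{b_{p-1}\rho^{-m/p}\}$, which contradicts the minimality of $m$.

In the inseparable case with $m\ge2$ we get $\bar a=\bar b^p$. If $p\nmid m-1$, then the form
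$b^p\rho^{-m}dt=b^p\rho^{-m}d\rho$ is exact. If $m=pj+1$, then it equals $(b\rho^{-j})^pd\rho/\rho$ and its class is
$\{b\rho^{-j-1}\}$, where $j+1<m$. In both situations $m$ is not minimal.

Finally, let $m=1$ and $\bar a=\bar b^p-\bar b$ in the inseparable case. Subtracting $(b^p-b)\,d\rho/\rho$ from $R\,dt$
removes the pole.
\end{proof}

\subsection{Proof of Proposition \ref{ram}}
All the above data are defined over a finite Galois extension $F_1$ of $F$. We spread them out over a dense open subset $B$ of
the curve of $F_1$, on which $t$ is an \'etale coordinate. We get an affine open set $\cU\subset\cX^\flat\times_CB$ meeting
$\Gamma$, on which $a$, $\rho$ and $w$ are regular and the $u_i$ are \'etale coordinates over $B$. Let $\Gamma_\cU$ be the
locus $\rho=0$. An irreducible variety over $F^s$ is geometrically irreducible. So, after shrinking $\cU$ and $B$, we may assume that:
\begin{itemize}
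\item the fibers of $\Gamma_\cU\to B$ are geometrically irreducible of dimension $M-1$;
\item $\cU\setminus\Gamma_\cU$ lies over $\cY^\flat$, and each $\cD_\al^\flat$ is given on $\cU$ by a power of $\rho$;
\item $a$ is invertible on $\cU$, and $\{R\}=\{P\}$ on the generic fiber of $\cU\setminus\Gamma_\cU$;
\item in the inseparable case with $m=1$, the cover $x^p-x=a$ of $\Gamma_\cU$ has geometrically irreducible fibers over $B$;
in the other cases $\rho^m\xi_iR$ is invertible on $\cU$ for the index $i$ of Lemma \ref{normal}.
\end{itemize}

Let $\Sigma$ consist of the places of large degree which split completely in $F_1$. By the Chebotarev theorem,
$\sum_{v\in\Sigma}q_v^{-1}=\infty$. For $v\in\Sigma$ choose a point of $B$ over $v$, so that $\cU$ gives a scheme over $\cO_v$. Put
\[
W_v=\{y\in\cU(\cO_v):\ \ord_v\rho(y)=1\}.
\]
This is a compact open subset of $Y(F_v)$, and (1) holds.

Let $\pi=t-t(v)$. The coordinates $u_i$ identify each residue disc of $\cU(\cO_v)$ with a translate of $(\pi\cO_v)^M$,
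preserving the measure. By the Lang--Weil estimate there are $(1+o(1))q_v^{M-1}$ discs centered on $\Gamma_\cU$.
In the separable case $W_v$ occupies the proportion $1-q_v^{-1}$ of each of them. In the inseparable case it contains them
entirely, because $\rho(y)=t-w(y)^p$ has derivative $1$. So $\tau_v(W_v)\sim q_v^{-1}$, which proves (2).

By \eqref{local}, $\eta(\sigma(y))=\psi\bra R(y)\ket_v$ on $W_v$. To prove (3) we consider three cases.

Let $m\ge2$. Let $\ve\in\cO_v$ act on each disc by changing one coordinate: by $u_i\mapsto u_i+\pi^{m-1}\ve$ if
$\xi_i=\pa_i$, and by $u_1\mapsto u_1+\pi^m\ve$ if $\xi_i=\rho\pa_1$. This action preserves $W_v$ and the measure. We claim that
\begin{equation}\label{taylor}
R(\ve\cdot y)\equiv R(y)+\gamma(y)\ve/\pi\pmod{\cO_v},\qquad \gamma(y)\in\cO_v^*.
\end{equation}
Indeed, the linear term of the Taylor expansion has this form, since $\ord_v(\xi_iR)(y)=-m$. In the separable case the
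other terms have order at least $2(m-1)-m\ge0$. In the inseparable case the same bound holds for the other terms coming from $a$.
Moreover, $\rho(y)$ is multiplied by an element of $1+\pi^{p(m-1)-1}\cO_v$. So $\rho(y)^{-m}$ changes by an element of order at
least $(p-1)(m-1)-2$, which is nonnegative unless $p=m=2$. For $p=m=2$ the change is integral as well, since
$(1+\pi\cO_v)^2\subset1+\pi^2\cO_v$. This proves \eqref{taylor}. It follows that $\bra R\ket_v$ is uniformly distributed in $\bF_p$
on each orbit of $\cO_v$.

Let $m=1$ in the separable case. If $y$ reduces to $x$ and $\rho(y)\equiv\lambda\pi$ modulo $\pi^2$, then
$\bra R(y)\ket_v=\Tr(a(x)/\lambda)$. For fixed $x$, the element $\lambda$ is uniformly distributed in $k_v^*$. So the
proportion in (3) is $(q_v/p-1)/(q_v-1)$.

Let $m=1$ in the inseparable case. Then $R(y)\,dt=a(y)\,d\rho(y)/\rho(y)$, so $\bra R(y)\ket_v=\Tr a(x)$. The cover in the last
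item of the list has $p$ rational points over $x$ if this trace vanishes, and none otherwise. It has $(1+o(1))q_v^{M-1}$ rational
points in total. So the proportion tends to $1/p$. \qed

\section{Equidistribution and the asymptotic formula}
\subsection{Averaging operators}
Let $C^\infty([G])$ be the space of locally constant complex functions on $[G]$, with the $L^2$-norm. The group $G(\bA)$
acts on it from the right by $\theta^g(x)=\theta(gx)$. This representation is unitary, and the vectors fixed by a compact open
subgroup form a finite-dimensional space. Hence it is a direct sum of irreducible representations, and Schur's lemma holds for them.

\begin{dfn}
A \emph{sampling system} consists of a set of places $\Sigma$ and, for $v\in\Sigma$, of nonempty compact open sets
$W_v\subset Y(F_v)$ and compactly supported probability measures $\nu_v$ on $G(F_v)$. We require that conditions (1) and (2) of
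Proposition \ref{ram} hold, and that the image of $\nu_v$ in $Y(F_v)$ is the normalized restriction of $\tau_v$ to $W_v$.
\end{dfn}

\begin{lem}\label{coll}
For each automorphic character $\eta\ne1$ there is a sampling system such that
\[
(\nu_v\times\nu_v)\{(g,\tilde g):\ \eta(g)=\eta(\tilde g)\}\le1-\frac1{2p},\qquad v\in\Sigma .
\]
\end{lem}
\begin{proof}
Replacing $\eta$ by a power can only increase the left hand side, so we assume that $\eta$ has order $p$. If $\eta$ is trivial
on $H(\bA)$, take $W_v$ from Proposition \ref{ram} and lift the measure by $\sigma$. The left hand side is at most
$p^{-2}+(1-p^{-1})^2+o(1)\le1-p^{-1}+o(1)$, and we discard finitely many places.

Otherwise, strong approximation for $H$ shows that $\eta$ is nontrivial on each $H(F_v)$, and hence on a finite cyclic subgroup of
it. For $v\notin S_0$ take $W_v=\cY(\cO_v)$. Let $\nu_v$ be the distribution of $\sigma(y)u$, where $y\in W_v$ and the element $u$
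of this subgroup are independent and uniformly distributed. The left hand side is then $1/p$.
\end{proof}

For a sampling system and a finite set $J\subset\Sigma$ put $\nu_J=\prod_{v\in J}\nu_v$ and $\theta_J=\int\theta^g\,d\nu_J(g)$.
This is a finite linear combination of translates of $\theta$.

\begin{prop}\label{contr}
Let $\Pi\subset C^\infty([G])$ be a nontrivial irreducible representation and let $\theta\in\Pi$. There exist $\ve\in(0,1)$ and a sampling
system such that $\|\theta_J\|\le(1-\ve)^{\#J}\|\theta\|$ for all finite $J\subset\Sigma$.
\end{prop}
\begin{proof}
Let $i$ be the smallest number such that $G_i(\bA)$ acts on $\Pi$ by a character $\chi$. This character is invariant under
conjugation by $G(\bA)$. It is trivial on $G_i(F)$, because for $z\in G_i(F)$ and $\theta_1\in\Pi$ we have
$\theta_1(x)=\theta_1(xz)=\chi(xzx^{-1})\theta_1(x)$.

Let $i=0$. Apply Lemma \ref{coll} to $\chi$. The values of $\chi$ are $p^N$-th roots of unity, so
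\[
\Bigl|\int\chi\,d\nu_v\Bigr|^2=\iint\mathrm{Re}\bigl(\chi(g)\overline{\chi(\tilde g)}\bigr)\,d\nu_v\,d\nu_v
\le1-\frac{1-\cos(2\pi/p^N)}{2p}.
\]
Since $\theta_J=\theta\prod_{v\in J}\int\chi\,d\nu_v$, the claim follows.

Let $i\ge1$. For $g\in G(\bA)$ and $z\in G_{i-1}(\bA)$ put $b(g,z)=\chi(gzg^{-1}z^{-1})$. Then
$\theta_1^{gz}=b(g,z)\theta_1^{zg}$ on $\Pi$, so $b$ is multiplicative in each argument. We claim that $\eta=b(\cdot,z)$ is nontrivial
for some $z\in G_{i-1}(F)$. Indeed, for $g\in G(F_v)$ the value $b(g,z)$ depends only on the component $z_v$, and $G_{i-1}(F)$ is dense in
$G_{i-1}(F_v)$. So if the claim fails, then $b=1$. By Schur's lemma $G_{i-1}(\bA)$ then acts by scalars, contrary to the choice of $i$.

The character $\eta$ is automorphic, and we apply Lemma \ref{coll} to it. For almost all $v$ the element $z_v\in G(F_v)$ fixes
$\theta$; we remove the other places from $\Sigma$. Let $g\in\prod_{v\in J}G(F_v)$. Then
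$(\theta^g)^{z_v}=\eta(g_v)\theta^g$ for all $v\in J$. Hence $\theta^g$ and $\theta^{\tilde g}$ are orthogonal unless
$\eta(g_v)=\eta(\tilde g_v)$ for all $v\in J$. This gives $\|\theta_J\|^2\le(1-\frac1{2p})^{\#J}\|\theta\|^2$.
\end{proof}

\subsection{Equidistribution}
For $\theta\in C^\infty([G])$ define a function $\theta^H$ on $Y(\bA)$ by $\theta^H(gy_0)=\int_{[H]}\theta(gu)\,du$. Then
\begin{equation}\label{period}
(\theta^g)^H(y)=\theta^H(gy),\qquad |\theta^H|^2\le(|\theta|^2)^H.
\end{equation}
For a box $\Om$ put
\[
I_\bd(\Om,\theta)=q^{-\ka\cdot\bd}\int_{y\in Y(\bA)\cap\Om,\ h(y)=\bd}\theta^H(y)\,dy .
\]
Thus $I_\bd(\Om,1)=q^{-\ka\cdot\bd}V(\Om,\bd)$. The proof of the next theorem combines two classical ideas. One is
to average over finitely many primes before applying the Cauchy--Schwarz inequality, as in the criterion of Daboussi and K\'atai
(see \cite{Ka}, \cite{BSZ}). The other is to remove the central character by passing to a square, as is done for nilmanifolds (see \cite{GT}).

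\begin{thm}\label{equi}
For each box $\Om$ and each $\theta\in C^\infty([G])$ one has
\[
I_\bd(\Om,\theta)=I_\bd(\Om,1)\int_{[G]}\theta+o(1),\qquad\bd\to\infty.
\]
\end{thm}
\begin{proof}
We prove by induction on $j$ that the claim holds for all boxes and all $\theta$ fixed by $G_j(\bA)$. For $j=0$ the function
$\theta$ is constant. Let $j\ge1$. We may assume that $\theta$ lies in a nontrivial irreducible representation $\Pi$ on which
$G_j(\bA)$ acts trivially, and we have to show that $I_\bd(\Om,\theta)\to0$.

By Schur's lemma $G_{j-1}(\bA)$ acts on $\Pi$ by scalars. So for each $\theta_1\in\Pi$ the function $|\theta_1|^2$ is fixed by
$G_{j-1}(\bA)$. For any box $\Om_1$, the Cauchy--Schwarz inequality and \eqref{period} give
$|I_\bd(\Om_1,\theta_1)|^2\le I_\bd(\Om_1,1)I_\bd(\Om_1,|\theta_1|^2)$. By the induction hypothesis and Corollary \ref{volcor},
\begin{equation}\label{CS}
\limsup_{\bd\to\infty}|I_\bd(\Om_1,\theta_1)|\le c_0\,\tau(\Om_1)\,\|\theta_1\|.
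\end{equation}
The constant $c_0$ depends neither on $\Om_1$ nor on $\theta_1$.

Take the sampling system of Proposition \ref{contr}. Let $S\subset\Sigma$ be a finite set of places at which $\Om_v=X(F_v)$.
For $J\subset S$ let $\Om_J$ be the box obtained from $\Om$ by putting $W_v$ at the places of $J$ and $X(F_v)\setminus W_v$ at the
places of $S\setminus J$. These boxes form a partition of $\Om$.

Fix $J$. For $v\in J$ choose a compact open neighborhood $W_v^0$ of $y_0$ in $Y(F_v)$, so small that $h_v$ is constant on it
and $(\theta_J)^H$ does not change when the $v$-component varies in it. Let $\Om_J^0$ be obtained from $\Om_J$ by replacing $W_v$ with
$W_v^0$ for $v\in J$. We integrate first over the components in $J$. By \eqref{period}, the mean value of $\theta^H$ over $\prod_{v\in J}W_v$ is
the value of $(\theta_J)^H$ at the point where these components are replaced by $y_0$. Therefore
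\[
I_\bd(\Om_J,\theta)=\prod_{v\in J}\frac{\tau_v(W_v)}{\tau_v(W_v^0)}\cdot I_{\bd-\bd_J}(\Om_J^0,\theta_J),
\]
where $\bd_J=\sum_{v\in J}(h_v(W_v)-h_v(W_v^0))$. Now \eqref{CS} gives
\[
\limsup_{\bd\to\infty}|I_\bd(\Om_J,\theta)|\le c_0\,\tau(\Om_J)\,\|\theta_J\|\le c_0\,\tau(\Om_J)(1-\ve)^{\#J}\|\theta\|.
\]
Summing over $J\subset S$, we obtain
\[
\limsup_{\bd\to\infty}|I_\bd(\Om,\theta)|\le
c_0\,\tau(\Om)\,\|\theta\|\prod_{v\in S}\Bigl(1-\ve\,\frac{\tau_v(W_v)}{\tau_v(X(F_v))}\Bigr).
\]
The numbers $\tau_v(X(F_v))$ are bounded and $\sum_{v\in\Sigma}\tau_v(W_v)$ diverges. So the product can be made arbitrarily small
by enlarging $S$.
\end{proof}

\subsection{The asymptotic formula}
\begin{proof}[Proof of Theorem \ref{th1}]
Let $\Om$ be a box. There is a compact open subgroup $\mathsf K\subset G(\bA)$ preserving $\Om$ and $h$. Indeed, at almost all places
the integral points of $G$ do so. At the other places we use the compactness of $X(F_v)$ and the fact that $h_v(gy)-h_v(y)$ extends to a
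locally constant function on $G(F_v)\times X(F_v)$, since the $D_\al$ are invariant. Put
\[
\Phi_\bd(g)=q^{-\ka\cdot\bd}\,\#\{y\in Y(F):\ gy\in\Om,\ h(gy)=\bd\}.
\]
This is a function on the finite set $\mathsf K\backslash G(\bA)/G(F)$, which does not depend on $\bd$.
Since $Y(F)=G(F)/H(F)$, unfolding the sum gives $\int_{[G]}\Phi_\bd\,\theta=I_\bd(\Om,\theta)$. Let
$\theta_0=1,\theta_1,\dots,\theta_k$ be an orthonormal basis of the $\mathsf K$-fixed functions. By Theorem \ref{equi},
\[
q^{-\ka\cdot\bd}N(\Om,\bd)=\Phi_\bd(1)=\sum_{l=0}^k\theta_l(1)\,I_\bd(\Om,\overline{\theta_l})=I_\bd(\Om,1)+o(1).
\]
It remains to apply Corollary \ref{volcor}. We note also that the sum over $l$ is $O(I_\bd(\Om,1))$.
So $q^{-\ka\cdot\bd}N(\Om,\bd)$ is bounded for all $\bd$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Write $\sH=q^{\ka\cdot h+\phi}$. Decomposing $\Om$ into boxes on which $\phi$ is constant and shifting $m$, we may assume that $\Om$ is a box
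and $\phi=0$. Then $N_m=\sum_{\ka\cdot\bd=m}N(\Om,\bd)$. By Lemma \ref{kappa} there are $O(m^{r-1})$ relevant $\bd$. For each fixed bound,
only $o(m^{r-1})$ of them have a coordinate below this bound. By the previous proof,
\[
q^{-m}N_m=\sum_{\ka\cdot\bd=m}I_\bd(\Om,1)+o(m^{r-1}).
\]
By Proposition \ref{vol} the sum is the coefficient of $T^m$ in
\[
U_\Om(T^{\ka_1},\dots,T^{\ka_r})\prod_\al(1-T^{\ka_\al e_\al})^{-1}.
\]
The coefficient of $T^m$ in the product over $\al$ vanishes if $e\nmid m$. For $e\mid m$ it is asymptotic to
$e\,m^{r-1}/((r-1)!\prod\ka_\al e_\al)$. Since $U_\Om\in\cA$, dominated convergence gives
$q^{-m}N_m=(\gamma_m+o(1))m^{r-1}$, where $\gamma_m$ has period $e$ and mean value
\[
\frac{c_0\tau(\Om)}{(r-1)!\prod\ka_\al e_\al}=\al^*(X)\tau(\Om)\frac{(\log q)^r}{(r-1)!}.
\]
This is the first claim. The second follows by summation against $q^{(1-s)m}$.
\end{proof}

\begin{example}
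Let $X$, $G$ and $H$ be defined over $\bF_q$, with geometrically irreducible $D_\al$. Let $N(\bd)$ be the number of
$\bF_q$-morphisms $f:C\to X$ whose image meets $Y$ and such that $\deg f^*D_\al=d_\al$. Theorem \ref{th1} says that
\[
\lim_{\bd\to\infty}\frac{N(\bd)}{q^{\ka\cdot\bd+n(1-g_C)}}=
\Bigl(\frac{\#\Pic^0(C)\,q^{1-g_C}}{q-1}\Bigr)^r\prod_v(1-q_v^{-1})^r\,\frac{\#X(k_v)}{q_v^n}.
\]
This applies to smooth Schubert varieties, with $G$ the unipotent radical of a Borel subgroup of a split semisimple group.
It also applies to their successive blow-ups along smooth geometrically irreducible $G$-stable centers.
\end{example}

\begin{example}
In the previous example let $X$ be a tower of $n$ successive $\bP^1$-bundles, for instance a Bott--Samelson resolution. Then $r=n$ and the
Euler product equals $\zeta_F(2)^{-n}$. Another such tower is the resolution of the degenerate flag variety of $SL_k$ constructed in
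\cite{FF}. It compactifies $\bG_a^n$ with $n=k(k-1)/2$, and its canonical bundle is pulled back from the degenerate flag variety. So
Theorem \ref{th2} also counts the points of given anticanonical height in the open orbit of this singular variety, with $r=k(k-1)/2$.
\end{example}

\end{document}
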